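\documentclass[oneside]{amsbook}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{questi}[thmi]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{section}{chapter}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\gu}{\mathrm{g}}

\title{Cutting and doubling for the simplicial volume\\ with applications to Gromov's question\\ on $L^2$-Betti numbers}
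\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked whether a closed aspherical manifold with zero simplicial volume must have zero $L^2$-Betti numbers. We prove that this is so, in every dimension, for all the manifolds produced by Davis' reflection group trick, for all Haken manifolds, and more generally for manifolds admitting a hierarchy.

We first study the operation of cutting a closed manifold along a $\pi_1$-injective hypersurface and doubling the result. We show that it increases the simplicial volume by at most a dimensional factor, while it at least doubles every $L^2$-Betti number. No amenability or curvature assumption is needed.

We then prove a converse of Gromov's Vanishing Theorem for the reflection group trick. For these manifolds, zero simplicial volume is equivalent to a combinatorial condition, to $\ell^1$-invisibility, and to being dominated by a space with an amenable cover of small multiplicity.
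\end{abstract}

\maketitle

\chapter*{Introduction}

\subsection*{Simplicial volume and $L^2$-Betti numbers}
The simplicial volume $\|M\|$ of a closed oriented $n$-manifold $M$ is the infimum of the $\ell^1$-norms of its real fundamental cycles~\cite{Gro82}. The main criterion for its vanishing is Gromov's Vanishing Theorem: if $M$ has an open cover of multiplicity at most $n$ which is \emph{amenable} (the fundamental group of each component of each member has amenable image in $\pi_1(M)$), then $\|M\|=0$. Frigerio and Moraschini gave a complete proof of this theorem along Gromov's lines in~\cite{FM23}. One of the motivating problems listed there is the following.

\begin{questi}[{\cite[page 232]{Gro93}}]\label{q}
Let $M$ be a closed oriented aspherical manifold with $\|M\|=0$. Do all the $L^2$-Betti numbers $b^{(2)}_k(M)$ of its universal covering vanish? In particular, is $\chi(M)=0$?
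\end{questi}

The answer is positive in dimension at most three, and Sauer proved that it is positive under the hypothesis of the Vanishing Theorem~\cite{Sau09}. The part about the Euler characteristic is also known for non-positively curved $4$-manifolds~\cite{KW} and for convex projective manifolds~\cite{BFR}. We refer the reader to~\cite{LMR22} for further cases, and for inheritance properties such as gluings along amenable boundaries.

Much less was known about the two most flexible constructions of aspherical manifolds: the reflection group trick, and gluing along arbitrary $\pi_1$-injective hypersurfaces. Milizia studied Question~\ref{q} for the manifolds associated to flag triangulations of spheres. He characterized the positivity of their simplicial volume in dimension three, and obtained partial results in dimension four~\cite{Mil} (see also~\cite{LW}). In this paper we answer Question~\ref{q} for both constructions, in every dimension. We do not settle it for all aspherical manifolds.

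Manifolds are compact, oriented, PL and of dimension $n\geq 3$, and homology has real coefficients unless otherwise stated. Invariants of disconnected manifolds are summed over the components.

\subsection*{Reflection manifolds and hierarchies}
By reflecting a manifold with corners $X$ across its facets one obtains a closed manifold $D(X)$ (see Chapter~\ref{corners} for precise definitions). We call $X$ a \emph{chamber} if it is connected, its boundary is non-empty, its facets are simply connected, and the components of $D(X)$ are aspherical. These components are called \emph{reflection manifolds}.

Davis proved that any aspherical manifold with boundary becomes a chamber when its boundary is divided into the cells dual to a flag triangulation~\cite{Dav83}, \cite[Section 11.1]{Dav08}. Hence every finite aspherical complex is a homotopy retract of a reflection manifold. For example, the fundamental group of a reflection manifold need not be residually finite~\cite{Mes90}.

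A \emph{hierarchy} for a closed manifold is a finite sequence of cuts along essential hypersurfaces which ends with a union of chambers. Reflection manifolds have hierarchies. So do the Haken $n$-manifolds of Foozwell and Rubinstein~\cite{FR11}, for which the final chambers are cells.

\begin{thmi}\label{main}
Let $M$ be a closed manifold admitting a hierarchy, for example a reflection manifold or a Haken manifold. If $\|M\|=0$, then
$$b_k^{(2)}(M)=0\quad\text{for every } k\ .$$
In particular, $\chi(M)=0$.
\end{thmi}

The same then holds for every manifold sharing a finite covering with such an $M$. Since a self-map of degree $d$ gives $|d|\cdot\|M\|\leq\|M\|$, we also get the following result, with no Hopfian assumption on the fundamental group.

\begin{cori}
If a closed manifold admits a hierarchy and a self-map of degree $d$ with $|d|\geq 2$, then its $L^2$-Betti numbers and its Euler characteristic vanish.
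\end{cori}

\subsection*{The Cutting Theorem}
Let $M_Z$ denote the manifold obtained by cutting $M$ along a two-sided hypersurface $Z$, and let $D(M_Z)$ be its double. The first ingredient of Theorem~\ref{main} is that our two invariants move in opposite directions when $M$ is replaced by $D(M_Z)$. Asphericity plays no role here.

\begin{thmi}[Cutting Theorem]\label{cut}
Let $M$ be a closed $n$-manifold, and let $Z\subseteq M$ be a closed two-sided hypersurface. Suppose that the components of $M_Z$ are $\pi_1$-injective in $M$ (this holds if the components of $Z$ are). Then:
\begin{enumerate}
\item $\|D(M_Z)\|\leq 2\,n!\,(n+1)^3(n+3)\,\|M\|$;
\item $b^{(2)}_k(D(M_Z))\geq 2\,b_k^{(2)}(M)$ for every $k$.
\end{enumerate}
\end{thmi}

Thus a positive answer to Question~\ref{q} for the components of $D(M_Z)$ gives a positive answer for $M$. In (1) one cannot replace $\|D(M_Z)\|$ by the relative simplicial volume of $M_Z$, as one sees by cutting $\Sigma\times S^1$ along a hyperbolic surface $\Sigma$.

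For a $\pi_1$-injective surface in a hyperbolic $3$-manifold, Agol, Storm and Thurston proved (1) with the optimal constant $2$, using the Ricci flow~\cite{AST07}. When $Z$ is $\pi_1$-injective with amenable components, (1) follows from Gromov's additivity theorem~\cite{Gro82,BBF14}. Our proof rests on the principle of Kneser and Haken that a hypersurface cuts a simplex into parallel slices and boundedly many other pieces. This principle was applied to simplicial volume by Agol~\cite{Ago} and Kuessner~\cite{Kue11}. The new point is that the slices can be absorbed into a simplicial complex $L^+$, which in a reflection group only involves virtually abelian subgroups.

Hierarchies were used by Davis and Edmonds~\cite{DE14} and by Okun and Schreve~\cite{OS16} to reduce problems on Euler characteristics and $L^2$-homology to Coxeter groups. Inequality (2) is a reduction of the same kind. Its proof is close in spirit to Friedman's maximum excess of a sheaf on a graph~\cite{Frd15}.

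\subsection*{A converse of the Vanishing Theorem}
For a graph $L$, let $L^+$ be the following simplicial complex. Its simplices are the finite sets $\tau$ of vertices such that each element of $\tau$ is adjacent to all the other elements of $\tau$, with at most one exception. If $L$ is the intersection graph of the facets of the universal covering of $X$, then there is a natural \emph{nerve map} $\partial X\to\pi_1(X)\backslash L^+$.

Recall that $M$ is \emph{$\ell^1$-invisible} if its fundamental class vanishes in $\ell^1$-homology. This implies $\|M\|=0$~\cite{Loh08}, and the converse is raised as a problem in~\cite[Section 7.3]{FM23}.

\begin{thmi}\label{converse}
Let $M$ be an $n$-dimensional reflection manifold with chamber $X$. The following conditions are equivalent:
\begin{enumerate}
\item $\|M\|=0$;
\item the nerve map sends $[\partial X]$ to zero in $H_{n-1}(\pi_1(X)\backslash L^+)$;
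\item there are a CW complex $Y$ with an amenable open cover of multiplicity at most $n$, and a map $Y\to M$ which is surjective on $H_n$;
\item $M$ is $\ell^1$-invisible.
\end{enumerate}
If they hold, then all the $L^2$-Betti numbers of $M$ vanish.
\end{thmi}

In particular, the manifold associated to a flag PL triangulation $S$ of the $(n-1)$-sphere with $1$-skeleton $L$ has positive simplicial volume if and only if $[S]\neq0$ in $H_{n-1}(L^+)$. This solves the characterization problem of~\cite{Mil} in every dimension, by a finite computation in linear algebra.

The same argument proves, for these manifolds, another conjecture of Gromov discussed in~\cite{FM23}.

\begin{thmi}\label{ricci}
Let $M$ be a closed non-positively curved Riemannian manifold which is homotopy equivalent to a reflection manifold. If the Ricci curvature of $M$ is negative definite at some point, then $\|M\|>0$.
\end{thmi}

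\chapter{Manifolds with corners}\label{corners}

In this chapter we define the operations of doubling and cutting, and we check that they are compatible with each other.

\section{Basic definitions}

\begin{defn}
A \emph{manifold with corners} is a manifold $X$ together with closed, possibly empty, subsets $\partial_1X,\dots,\partial_\ell X$, subject to the following condition. A point lying in exactly $k$ of these subsets has a neighbourhood PL homeomorphic to $[0,\infty)^k\times\R^{n-k}$, in which they correspond to the $k$ coordinate faces. A \emph{facet of colour $i$} is a component of $\partial_iX$. We use the same words for coverings of $X$.

For $I\subseteq\{1,\dots,\ell\}$ we set
$$D_I(X)=\big((\Z/2)^I\times X\big)\big/\!\sim\ ,\qquad (a,p)\sim(a+e_i,p)\ \text{ if } i\in I,\ p\in\partial_iX\ .$$
This is a manifold with corners, whose colours are those not in $I$. When $I$ contains all the colours we obtain the closed manifold $D(X)$.
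\end{defn}

Suppose that $X$ is connected, and let $G=\pi_1(X)$. The \emph{facet graph} $L$ has one vertex for each facet of the universal covering $\wX$, and two distinct facets are adjacent if they intersect. Let $W_I$ be the right-angled Coxeter group with one generator $s_u$ for each facet $u$ of $\wX$ with colour in $I$, in which adjacent facets give commuting generators. Let
$$c\colon W_I\rtimes G\to(\Z/2)^I$$
be the homomorphism which kills $G$ and sends $s_u$ to $e_i$ if $u$ has colour $i$. The group $W_I\rtimes G$ acts on
$$\calU_I=(W_I\times\wX)\big/\!\sim\ ,\qquad (w,p)\sim(ws_u,p)\ \text{ if }p\in u\ .$$
Now $\wX$ is simply connected, facets are connected, and facets with commuting generators intersect. By~\cite[Theorem 9.1.3]{Dav08}, these conditions imply that $\calU_I$ is simply connected. Point stabilizers inject under $c$, so $\ker c$ acts freely on $\calU_I$. The quotient is a component of $D_I(X)$, and all the components are isomorphic. Hence each of them has fundamental group $\ker c$.

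\section{Essential hypersurfaces}\label{ess}

A \emph{hypersurface} in $X$ is a compact codimension-one submanifold $Z$ with a neighbourhood $Z\times[-1,2]$ on which the corner structure is a product. We set $X_Z=X\setminus(Z\times(0,1))$, and we give $Z\times\{0,1\}$ the new colour $\ell+1$.

Let $X$ be connected. A \emph{piece} is a component of the preimage of $X_Z$ in $\wX$, and a \emph{slab} is a component of the preimage of $Z\times[0,1]$. By collapsing pieces to vertices and slabs to edges we obtain a $G$-equivariant map
$$t\colon\wX\to T$$
onto a graph. The fibres of $t$ are connected and $\wX$ is simply connected, so $T$ is a tree. We denote by $\wX_x$ the piece over the vertex $x$. For every facet $u$ of $\wX$, the set $T_u=t(u)$ is a subtree.

\begin{defn}
The hypersurface $Z$ is \emph{essential} if the following conditions hold for every component of $X$:
\begin{itemize}
\item[(E1)] the pieces are simply connected, i.e.\ the components of $X_Z$ are $\pi_1$-injective;
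\item[(E2)] the intersection of a facet of $\wX$ with a piece is connected or empty;
\item[(E3)] if two intersecting facets of $\wX$ both meet a piece, then they intersect in that piece.
\end{itemize}
A \emph{hierarchy} for a closed manifold $M$ is a sequence $M=X_0,X_1,\dots,X_m$ in which $X_{i+1}$ is obtained by cutting $X_i$ along an essential hypersurface, and every component of $X_m$ is a chamber.
\end{defn}

For a closed manifold, (E2) and (E3) are empty conditions. In general, the three conditions say that $\wX_x$ is the universal covering of a component of $X_Z$, whose fundamental group is the stabilizer $G_x$, and whose facet graph $L_x$ is as follows:
\begin{itemize}
\item its vertices are the facets $u$ with $x\in T_u$, and the edges $e$ of $T$ at $x$;
\item $u$ and $u'$ are adjacent in $L_x$ if and only if they are adjacent in $L$;
\item $u$ and $e$ are adjacent if and only if $e\subseteq T_u$;
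\item two edges $e,e'$ are never adjacent.
\end{itemize}

\begin{lemma}\label{doubles}
Let $X$ be a manifold with corners with $\ell$ colours.
\begin{enumerate}
\item The hypersurface $\partial_\ell X$ is essential in $D_{\{\ell\}}(X)$, and cutting along it gives two copies of $X$.
\item If $Z$ is essential in $X$, then $D(Z)$ is essential in $D(X)$, and the double of $D(X)_{D(Z)}$ is $D(X_Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Folding retracts $D_{\{\ell\}}(X)$ onto either copy of $X$, which gives (E1). The folding lifts to a colour-preserving retraction $r$ of the universal covering onto any given piece $P$. If a facet $u$ meets $P$, then $r(u)$ is connected, has the colour of $u$, and meets $u$. Hence $r(u)=u\cap P$. This gives (E2), and (E3) follows from $r(u\cap u')\subseteq u\cap u'\cap P$.

(2) We have $D(X)_{D(Z)}=D_{\{1,\dots,\ell\}}(X_Z)$, which proves the last assertion. The facets of $\wX_x$ with colour at most $\ell$ form a full subgraph of $L$, so their Coxeter group injects into that of $L$. Now (E1) follows from the description of fundamental groups in the previous section.
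\end{proof}

By (1), every reflection manifold has a hierarchy.

\begin{rem}
In a Haken hierarchy the hypersurfaces are $\pi_1$-injective, which gives (E1), and the boundary patterns are \emph{useful}~\cite{FR11}. Usefulness implies that in each piece two facets have connected or empty intersection, and three pairwise intersecting facets have a common point.

Conditions (E2) and (E3) follow. Indeed, the components of the intersections of a facet $u$ with pieces and slabs are the vertices and edges of a connected graph. By the first property this graph maps to $T$ locally injectively, hence injectively, and this is (E2). By the second property, if $u$ and $u'$ intersect in a piece and both enter an adjacent slab, then they intersect in the next piece. Walking along $T_u\cap T_{u'}$ gives (E3). Finally, Haken cells are dual to flag spheres~\cite{DE14}, so they are chambers.
\end{rem}

\chapter{The guts norm}

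This chapter is devoted to the first inequality of the Cutting Theorem. We introduce a norm for manifolds with corners which is controlled under cutting, and then we compare it with the simplicial volume of the double.

\section{Definition of the norm}

For a set $\Omega$, let $C_*(\Omega)$ be the chain complex with basis $\Omega^{k+1}$ in degree $k$. For a simplicial pair $(Y,Y')$, let $C^\Delta_*(Y,Y')$ be the complex of oriented simplicial chains. If a group $G$ acts on the pair, then
$$B_*(G;Y,Y')=\big(C_*(G)\otimes C_*^\Delta(Y,Y')\big)_G$$
computes the equivariant homology $H^G_*(Y,Y')$. All these complexes carry the $\ell^1$-norms of their obvious bases, and their homology carries the quotient seminorm. We use the same symbol for a simplicial complex and its realization.

Let $X$ be a connected manifold with corners, with fundamental group $G$ and facet graph $L$. Let $CL^+$ be the cone over $L^+$, with apex $o$.

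A family of continuous functions $\lambda_u\colon\wX\to[0,1]$, indexed by the facets, is \emph{adapted} if it is $G$-invariant and locally finite, $\lambda_u=1$ on $u$, and $\lambda_u\lambda_{u'}=0$ whenever $u\cap u'=\emptyset$. Such families exist. Take the barycentric subdivision of an invariant triangulation in which facets are subcomplexes, and let $\lambda_u$ be the piecewise linear function which is $1$ on the vertices in $u$ and $0$ on the others.

Given an adapted family, put $\lambda_o=1-\max_u\lambda_u$ and
\begin{equation}\label{f}
f=\frac{\lambda_o\cdot o+\sum_u\lambda_u\cdot u}{\lambda_o+\sum_u\lambda_u}\ \colon\ (\wX,\partial\wX)\longrightarrow(CL^+,L^+)\ .
\end{equation}
The restriction of $f$ to the boundary induces the \emph{nerve map} $\partial X\to G\backslash L^+$. Any two adapted families are joined to their pointwise minimum by segments of adapted families, so $f$ is unique up to equivariant homotopy.

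\begin{defn}
The \emph{guts class} of $X$ is
$$[X]_\gu=f_*[X,\partial X]\ \in\ H_n^G(CL^+,L^+)\ ,$$
and the \emph{guts norm} $\|X\|_\gu$ is its seminorm.
\end{defn}

If $X$ is closed, then $L$ is empty and $[X]_\gu$ is the image of $[X]$ in $H_n(G)$. Hence $\|X\|_\gu=\|X\|$ by Gromov's Mapping Theorem~\cite{Gro82,FM23}.

\section{The Cutting Lemma}

Let $A_n=(n+1)^3(n+3)$.

\begin{lemma}[Cutting Lemma]\label{cutlemma}
If $Z$ is an essential hypersurface in $X$, then
$$\|X_Z\|_\gu\leq A_n\|X\|_\gu\ .$$
\end{lemma}

We may assume that $X$ is connected, and we keep the notation of Section~\ref{ess}. Let $J$ be the join of $L^+$ with the full simplex on the vertices of $T$. For a vertex $x$ of $T$, let $\Delta_x$ be the full simplex on $o$ and the vertices of $L_x$. If $y$ is a vertex of $T$ we put $T_y=\{y\}$, so that a subtree $T_v$ is now attached to every vertex $v$ of $J$. We define a simplicial map $r_x\colon J\to\Delta_x$ by
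$$
r_x(v)=\begin{cases}
o&\text{if }v=x\ ,\\
v&\text{if $v$ is a facet and }x\in T_v\ ,\\
\text{the edge at $x$ which points towards }T_v&\text{if }x\notin T_v\ .
\end{cases}
$$

\begin{lemma}\label{count}
We have $r_x(L^+)\subseteq L_x^+$. Moreover, if $\omega$ is a $k$-simplex of $J$, then $r_x(\omega)$ is a simplex of $L_x^+$ for all but at most $(k+1)(k+3)$ vertices $x$.
\end{lemma}
\begin{proof}
Let $u,u'$ be adjacent in $L$, so that $T_u\cap T_{u'}\neq\emptyset$. If both subtrees contain $x$, then $u$ and $u'$ are adjacent in $L_x$. If only $T_u$ does, then it contains the edge $r_x(u')$. If neither does, then $r_x(u)=r_x(u')$. Thus $r_x$ sends adjacent vertices to adjacent or equal ones, which implies the first statement.

Choose a vertex in $T_v$ for each $v\in\omega$, and let $H$ be the convex hull of these vertices. Call a vertex of $H$ \emph{special} if its valence in $H$ is not $2$, or if it is a vertex of valence at most $1$ of some $T_v\cap H$, $v\in\omega$. Every subtree of $H$ has at most $k+1$ vertices of valence at most $1$, and $H$ has at most $k+1$ vertices of valence at least $3$. So there are at most $(k+1)(k+3)$ special vertices.

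Let $x$ be a vertex of $T$ which is not special. If $x\in H$, let $\eta$ be the set of the two edges of $H$ at $x$. Otherwise, let $\eta$ consist of the edge at $x$ which points towards $H$. Take $v\in\omega$, and recall that $T_v$ meets $H$. If $x\notin T_v$, then $r_x(v)\in\eta$. If $x\in T_v$, then $T_v$ contains every edge in $\eta$, so $v$ is a facet, and it is adjacent in $L_x$ to every element of $\eta$. The facets in $\omega$ form a simplex of $L^+$, and $\eta$ has at most two elements. Therefore $r_x(\omega)$ is a simplex of $L_x^+$.
\end{proof}

\begin{proof}[Proof of the Cutting Lemma]
We construct chain maps
$$
B_*(G;CL^+,L^+)\xrightarrow{\ \alpha\ }B_*(G;J,L^+)\xrightarrow{\ \beta\ }
\bigoplus_xB_*(G_x;\Delta_x,L_x^+)\xrightarrow{\ \rho\ }\bigoplus_xB_*(G_x;CL_x^+,L_x^+)\ ,
$$
where $x$ runs over representatives of the $G$-orbits of vertices, i.e.\ over the components of $X_Z$. We write oriented simplices as exterior products of their vertices.

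\smallskip
\emph{The map $\alpha$.} Fix a vertex $y$ of $T$, and set
$$
\alpha\big((g_0,\dots,g_p)\otimes (o\wedge\tau)\big)=\sum_{i=0}^p(g_0,\dots,g_i)\otimes(g_iy\wedge\dots\wedge g_py\wedge\tau)\ ,
$$
where $\tau$ is a possibly empty simplex of $L^+$. This is a chain map, since it is induced by the Alexander--Whitney diagonal of $C_*(G)$. Its norm in degree $n$ is at most $n+1$.

Let $q\colon J\to CL^+$ collapse all the vertices of $T$ to $o$. It kills the terms with $i<p$, so $q_*\alpha$ is the identity. Since $J$ and $CL^+$ are contractible, $q_*$ is an isomorphism on homology. Hence $\alpha$ induces its inverse.

\smallskip
\emph{The map $\beta$.} By Lemma~\ref{count}, the sum of the $r_x$ over all the vertices of $T$ is a $G$-equivariant chain map
$$C^\Delta_*(J,L^+)\longrightarrow\bigoplus_{x\in T}C_*^\Delta(\Delta_x,L_x^+)\ .$$
We tensor it with $C_*(G)$ and take coinvariants. The target becomes the sum, over orbit representatives, of the complexes $(C_*(G)\otimes C^\Delta_*(\Delta_x,L^+_x))_{G_x}$. We then apply $G_x$-equivariant retractions $G\to G_x$ to the first factors. The resulting map $\beta$ has norm at most $(n+1)(n+3)$ in degree $n$.

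\smallskip
\emph{The map $\rho$.} Let $(\Lambda,d)$ be the augmented chain complex of $\Delta_x$, let $K\subseteq\Lambda$ be that of $L_x^+$, and let $P\colon\Lambda\to K$ be the coordinate projection. Then $C^\Delta_*(\Delta_x,L_x^+)=\Lambda/K$ and $C^\Delta_*(CL^+_x,L_x^+)=(K+o\wedge K)/K$. Set
$$\rho(\omega)=o\wedge(Pd\omega-dP\omega)\quad\bmod K\ .$$
This map vanishes on $K$. It is a chain map, because both $d\rho(\omega)$ and $\rho(d\omega)$ are equal to $-o\wedge dPd\omega$ modulo $K$. It is $G_x$-equivariant, it has norm at most $n+1$ in degrees up to $n$, and it fixes $o\wedge K$. So on equivariant homology it inverts the isomorphism induced by the inclusion $CL_x^+\subseteq\Delta_x$.

\smallskip
\emph{The image of the guts class.} The composition $\rho\beta\alpha$ has norm at most $A_n$. It remains to show that it sends $[X]_\gu$ to the sum of the guts classes of the components of $X_Z$.

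Choose an adapted family such that $\lambda_u$ vanishes on every piece and every slab that $u$ does not meet. For this it suffices to make pieces and slabs subcomplexes in the construction above. Let $F\colon(\wX,\partial\wX)\to(J,L^+)$ be given by formula~\eqref{f}, with $o$ replaced by the point $t(p)\in T\subseteq J$ when evaluating at $p$. Then $qF=f$, so $\alpha[X]_\gu=F_*[X,\partial X]$.

Let $N_x$ be the union of $\wX_x$ and the adjacent slabs. As a manifold with corners, it is $G_x$-equivariantly isomorphic to $\wX_x$. We claim that $r_xF$ sends the complement of $\mathring N_x=N_x\setminus\partial N_x$ into $L_x^+$. On $\partial\wX$ this follows from Lemma~\ref{count}. For any other point $p\notin\mathring N_x$, the point $t(p)$ lies outside the open star of $x$, beyond some edge $e$ at $x$, so that $r_x(t(p))=e$. The facets $u$ with $\lambda_u(p)>0$ are pairwise adjacent, and each $T_u$ has a vertex beyond $e$. Hence each $r_x(u)$ is equal or adjacent to $e$, and the claim follows.

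Compact subsets of $J$ lie in finite subcomplexes, so $\sum_x(r_x)_*$ is also defined on relative singular chains $S_*$, where it induces the same map as $\beta$ on equivariant homology. By the claim, its composition with $F_*$ factors as
$$
S_*(\wX,\partial\wX)\longrightarrow\bigoplus_{x\in T}S_*(\wX,\wX\setminus\mathring N_x)\longrightarrow\bigoplus_{x\in T}S_*(\Delta_x,L_x^+)\ .
$$
By excision, the first map takes $[X,\partial X]$ to the sum of the relative fundamental classes of the manifolds $G_x\backslash N_x$. So the $x$-component of $\beta\alpha[X]_\gu$ is the image of the fundamental class of $G_x\backslash N_x$ under $r_xF\colon(N_x,\partial N_x)\to(\Delta_x,L_x^+)$.

For an edge $e$ at $x$, let $\lambda_e\colon N_x\to[0,1]$ be the distance from $t(p)$ to $x$ on the slab of $e$, and zero elsewhere. The $\lambda_e$ and the restrictions of the $\lambda_u$, $x\in T_u$, form an adapted family on $N_x$. Let $f_x$ be the associated map~\eqref{f}. For $p\in\partial N_x$, both $f_x(p)$ and $r_xF(p)$ lie in the simplex of $L_x^+$ spanned by the vertices $v$ of $L_x$ with $\lambda_v(p)>0$. Thus the linear homotopy between $f_x$ and $r_xF$ in $\Delta_x$ is an equivariant homotopy of pairs. It follows that the $x$-component of $\rho\beta\alpha[X]_\gu$ is the guts class of $G_x\backslash\wX_x$.
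\end{proof}

\section{The guts norm and the double}

Let $M$ be closed and connected, let $\G=\pi_1(M)$, and let $\calV$ be a non-empty $\G$-set. We denote by $E\calV$ the realization of the simplicial set whose $k$-simplices are the elements of $\calV^{k+1}$. It is a contractible $\G$-CW complex, so there is an equivariant map $\wM\to E\calV$, unique up to homotopy. Let
$$[M]_\calV\ \in\ H_n(\G\backslash E\calV)=H_n\big(C_*(\calV)_\G\big)$$
be the image of the fundamental class.

If the stabilizers of $\calV$ are amenable, then the invariant bounded cochains on $\calV$ compute the bounded cohomology of $\G$ isometrically~\cite[Section 4.9]{Fri17}. By duality and the Mapping Theorem, in this case
\begin{equation}\label{amen}
\|M\|=\big\|[M]_\calV\big\|_1\ .
\end{equation}

\begin{prop}\label{theta}
Let $X$ be a connected manifold with corners with $\ell$ colours, none of which is empty, and let $M=D(X)$. There are a countable $\G$-set $\calV$ with virtually abelian stabilizers, and a linear map
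$$\Theta\colon H_n^G(CL^+,L^+)\to H_n(\G\backslash E\calV)$$
of norm at most $2^\ell n!$, such that $\Theta[X]_\gu=[M]_\calV$.
\end{prop}
\begin{proof}
We use the notation of Chapter~\ref{corners} with all the colours, and we drop the index $I$. Thus $\G=\ker c$ has index $2^\ell$ in $\widehat G=W\rtimes G$, and $\wM=\calU$. Let $\varepsilon\colon\widehat G\to\{\pm1\}$ be trivial on $G$ and equal to $-1$ on every $s_u$. It is trivial on $\G$.

For a possibly empty simplex $\tau$ of $L^+$, let $W(\tau)$ be generated by the $s_u$ with $u\in\tau$. By the definition of $L^+$, this is a finite product of groups of order two and infinite dihedral groups. So it is virtually abelian. We set
$$\calV=\bigsqcup_\tau\widehat G/W(\tau)\ .$$

After subdividing $L^+$ barycentrically, $Q=EG\times CL^+$ is the realization of the simplicial set of sequences
$$\big((g_0,\tau_0),\dots,(g_k,\tau_k)\big)\ ,\qquad \tau_0\subseteq\dots\subseteq\tau_k\ ,$$
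where the apex corresponds to $\tau=\emptyset$. Let $Q_u$ be the subcomplex defined by $u\in\tau_0$. The union of the $Q_u$ is $EG\times L^+$. The assignment $(g,\tau)\mapsto g\,W(g^{-1}\tau)$ defines a $G$-equivariant simplicial map $\psi\colon Q\to E\calV$. The stabilizer of $\psi(g,\tau)$ is $W(\tau)$, so $s_u$ fixes $\psi(Q_u)$ pointwise.

For a simplicial or singular chain $z$ in $Q$, consider the chain
$$\Theta(z)=\sum_{\gamma\in\G\backslash\widehat G}\varepsilon(\gamma)\,\gamma\,\psi(z)$$
in $\G\backslash E\calV$. Replacing $\gamma$ by $\gamma g$ shows that $\Theta$ is $G$-invariant. Replacing $\gamma$ by $\gamma s_u$ shows that it vanishes on chains in $Q_u$. The sum of the chain complexes of the subcomplexes $Q_u$ computes the homology of their union, so $\Theta$ induces a map on $H_n^G(CL^+,L^+)$.

Subdivision and the shuffle map turn a generator $(g_0,\dots,g_p)\otimes(o\wedge\tau)$ of degree $n$ into $\binom np(n-p)!\leq n!$ simplices of $Q$. This gives the bound on the norm.

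Finally, choose a $G$-map $h\colon\wX\to EG$. At a point of the facet $u$ we have $\lambda_o=0$, and $\lambda_u$ is a largest coordinate of $f$. Hence $(h,f)$ sends $u$ into $Q_u$, and $\psi\circ(h,f)$ extends to a $\widehat G$-map $\calU\to E\calV$. Let $z$ be a lift to $\wX$ of the fundamental cycle of an ordered triangulation of $X$ in which the facets are subcomplexes. Then $\sum_\gamma\varepsilon(\gamma)\gamma z$ projects to a fundamental cycle of $M$. Therefore $\Theta[X]_\gu=[M]_\calV$.
\end{proof}

\begin{thm}\label{compare}
For every manifold with corners $X$ with $\ell$ colours,
$$(2/A_n)^{\ell}\,\|X\|_\gu\ \leq\ \|D(X)\|\ \leq\ 2^\ell n!\,\|X\|_\gu\ .$$
\end{thm}
\begin{proof}
An empty colour only doubles the number of components of $D(X)$. So the upper bound follows from Proposition~\ref{theta} and~\eqref{amen}, applied to each component of $X$.

For the lower bound, put $Y_j=D_{\{j+1,\dots,\ell\}}(X)$, so that $Y_0=D(X)$, $Y_\ell=X$ and $Y_{j-1}=D_{\{j\}}(Y_j)$. Lemma~\ref{doubles}(1) and the Cutting Lemma give $2\|Y_j\|_\gu\leq A_n\|Y_{j-1}\|_\gu$. We conclude because $\|Y_0\|_\gu=\|D(X)\|$.
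\end{proof}

\begin{proof}[Proof of Theorem~\ref{cut}(1)]
The manifold $M_Z$ has one colour. Hence
$$\|D(M_Z)\|\leq 2\,n!\,\|M_Z\|_\gu\leq 2\,n!\,A_n\|M\|\ .\qedhere$$
\end{proof}

\chapter{$L^2$-Betti numbers}

We now prove the second inequality of the Cutting Theorem, together with a criterion for the vanishing of $L^2$-Betti numbers. We refer the reader to~\cite[Chapters 1 and 8]{Luc02} for the von Neumann dimension and its basic properties.

\section{Cutting and doubling}

\begin{proof}[Proof of Theorem~\ref{cut}(2)]
We may assume that $M$ is connected. Let $\G=\pi_1(M)$ act on the tree $T$ of Section~\ref{ess}, whose edges are oriented by the coordinate of the slabs. Fix a triangulation compatible with $Z\times[0,1]$. Let $\calH_{k,x}$ and $\calH_{k,e}$ be the reduced $\ell^2$-homology in degree $k$ of the piece $x$ and of the slab $e$. For each vertex $x$, the inclusions of the ends of the slabs induce a bounded map
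$$j_x\colon\bigoplus_{e\ni x}\calH_{k,e}\to\calH_{k,x}\ .$$
Here and below, sums are Hilbert sums. Let
$$\varphi_k\colon\bigoplus_e\calH_{k,e}\to\bigoplus_x\calH_{k,x}\ ,\qquad\varphi_k(\eta)_x=j_x\big((\pm\eta_e)_{e\ni x}\big)\ ,$$
where the sign depends on whether $e$ ends or starts at $x$. Denote by $z_k$, $w_k$ and $\kappa_k$ the $\G$-dimensions of the source, the target and the kernel of $\varphi_k$. The Mayer--Vietoris sequence is weakly exact~\cite[Theorem 1.21]{Luc02}, so
\begin{equation}\label{mv}
b_k^{(2)}(M)=w_k-z_k+\kappa_k+\kappa_{k-1}\ .
\end{equation}

By Lemma~\ref{doubles}(1), the same formula applies to $D(M_Z)$ cut along $\partial M_Z$. Let $z'_k,w'_k,\kappa'_k$ be the corresponding numbers. The pieces and slabs are copies of the previous ones, with the same stabilizers, and each orbit now occurs twice. Dimension is invariant under induction, so $z_k'=2z_k$ and $w_k'=2w_k$. By~\eqref{mv}, it suffices to prove that $\kappa_k'\geq2\kappa_k$ for every $k$.

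Let $V_e\subseteq\calH_{k,e}$ be the closure of the projection of $\ker\varphi_k$ to the coordinate $e$. Let $V_x$ be the kernel of the restriction of $j_x$ to $\bigoplus_{e\ni x}V_e$. These subspaces are permuted by $\G$. Consider
$$\delta\colon\bigoplus_xV_x\to\bigoplus_eV_e\ ,\qquad(\delta\xi)_e=\xi_{x,e}+\xi_{x',e}\ ,$$
where $x,x'$ are the endpoints of $e$. The formula $\xi_{x,e}=\pm\eta_e$ identifies $\ker\varphi_k$ with $\ker\delta$.

We claim that $\delta$ has dense image. Take $\eta\in\ker\varphi_k$ and an edge $e$. Let $\xi$ correspond to $\eta$, and let $\xi'$ agree with $\xi$ on one side of $e$ and vanish on the other side. Then $\delta\xi'$ is equal to $\pm\eta_e$ at $e$, and to zero at all the other edges. Such vectors are dense in $V_e$, which proves the claim. By additivity of the dimension,
\begin{equation}\label{kappa}
\kappa_k=\sum_{x}\dim_{\G_x}V_x-\sum_{e}\dim_{\G_e}V_e\ ,
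\end{equation}
where the sums run over orbit representatives.

We now place the same spaces $V_x,V_e$ on the pieces and slabs of $D(M_Z)$. The two sides of a slab assign to it the same subspace, because the double is glued by the identity. We obtain a map $\delta'$, defined in the same way as $\delta$, whose kernel embeds into the kernel which defines $\kappa'_k$. Hence $\kappa'_k$ is at least the dimension of the source of $\delta'$ minus that of its target. By~\eqref{kappa}, this difference is $2\kappa_k$.
\end{proof}

\section{A vanishing criterion}

The following is a homological counterpart of Sauer's theorem on amenable covers~\cite{Sau09}.

\begin{prop}\label{acyclic}
Let $M$ be a closed connected aspherical $n$-manifold with fundamental group $\G$, and let $\calV$ be a non-empty $\G$-set with virtually abelian stabilizers. If $[M]_\calV=0$, then $b_k^{(2)}(M)=0$ for every $k$.
\end{prop}
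\begin{proof}
Let $\calA$ be the $*$-algebra of operators affiliated to the von Neumann algebra of $\G$, on which $\G$ acts by left multiplication. We use three facts from~\cite[Chapter 8]{Luc02}. The ring $\calA$ is von Neumann regular. An element of the von Neumann algebra which is injective on $\ell^2\G$ is invertible in $\calA$. Finally, $b_k^{(2)}(M)$ is the dimension of $H_k(M;\calA)$.

Let $A<\G$ be non-trivial and virtually abelian. Since $\G$ is torsion-free, $A$ has an abelian subgroup $A_0$ of finite index containing an element $g$ of infinite order. The element $1-g$ acts on $H^*(A_0;\calA)$ as zero, because $g$ is central in $A_0$. It also acts invertibly, because it is injective on $\ell^2\G$. So $H^*(A_0;\calA)=0$, and $H^*(A;\calA)=0$ by transfer.

By Shapiro's Lemma, $C_*(\calV)$ is therefore a resolution of $\R$ by modules which are acyclic for $\operatorname{Hom}_\G(-,\calA)$. Hence every class in $H^*(M;\calA)$ is the pull-back of an equivariant $\calA$-valued cocycle on $\calV$.

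Let $a,b$ be two such cocycles, of degrees $k$ and $n-k$. The formula
$$(v_0,\dots,v_n)\longmapsto a(v_0,\dots,v_k)^*\,b(v_k,\dots,v_n)$$
defines a $\G$-\emph{invariant} cocycle. Its value on $[M]_\calV$ is zero by hypothesis. Thus
$$\langle a,b\cap[M]\rangle=0\quad\text{for all }a\in H^k(M;\calA),\ b\in H^{n-k}(M;\calA)\ ,$$
where the pairing is induced by $\langle a,\sigma\otimes y\rangle=a(\sigma)^*y$. By Poincar\'e duality, every element of $H_k(M;\calA)$ has the form $b\cap[M]$.

The cellular chains of $M$ with coefficients in $\calA$ are finitely generated free right $\calA$-modules. By regularity, the boundaries form a direct summand. So every non-zero homology class is detected by an $\calA$-linear functional which vanishes on boundaries, i.e.\ by some $\langle a,\cdot\rangle$. We conclude that $H_k(M;\calA)=0$.
\end{proof}

\chapter{The converse of the Vanishing Theorem}

For a chamber, the guts class is detected in a finite-dimensional space, so it is zero as soon as its norm is. In this chapter we draw the consequences of this fact, and we complete the proofs of the results stated in the introduction.

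\section{Reflection manifolds}

\begin{proof}[Proof of Theorem~\ref{converse}]
We may assume that no colour is empty, so that $M=D(X)$. Being a retract of $M$, the manifold $X$ is aspherical. Hence $G=\pi_1(X)$ is torsion-free, and $H_n(G)=H_n(X)=0$. The facets of $X$ are simply connected, so the facets of $\wX$ are compact. It follows that $L$ is locally finite, and that $G$ acts freely on $L^+$ with finitely many orbits of vertices. The connecting homomorphism
$$\partial\colon H_n^G(CL^+,L^+)\to H_{n-1}^G(L^+)=H_{n-1}(G\backslash L^+)$$
is injective, since $H^G_n(CL^+)=H_n(G)=0$. It sends $[X]_\gu$ to the class appearing in (2). Thus (2) is equivalent to $[X]_\gu=0$.

\smallskip
(1)$\Rightarrow$(2). By Theorem~\ref{compare} we have $\|X\|_\gu=0$. The map $\partial$ is induced by sending $(g)\otimes(o\wedge\tau)$ to $\tau$, and all the other generators to zero. So $\partial[X]_\gu$ is represented by cycles in $C^\Delta_{n-1}(L^+)_G$ of arbitrarily small norm.

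A simplex of $L^+$ with at least three vertices has diameter at most $2$ in $L$. Since $n\geq3$, the space $C^\Delta_{n-1}(L^+)_G$ is finite-dimensional. The boundaries form a closed subspace of it, so $\partial[X]_\gu=0$.

\smallskip
(2)$\Rightarrow$(3). By Proposition~\ref{theta} we have $[M]_\calV=0$, where $\calV$ has virtually abelian stabilizers. Proposition~\ref{acyclic} then gives the vanishing of the $L^2$-Betti numbers of $M$.

We construct $Y$ from the relationship between amenable covers and group actions described in~\cite{LS20}. Let $E=E\calV$, let $E'$ be its $(n-1)$-skeleton, and let $Y=\G\backslash(\wM\times E')$. Both $H_n^\G(E,E')$ and $H_n(\G\backslash E,\G\backslash E')$ are equal to the coinvariants of the cellular $n$-chains of $E$ modulo boundaries. So the class $[M]\in H_n(M)=H_n^\G(E)$ vanishes in $H_n^\G(E,E')$, and it comes from $H_n^\G(E')=H_n(Y)$.

For $0\leq i\leq n-1$, thicken the open $i$-cells of $E'$ by adding radial collars in the higher cells, one skeleton at a time. This gives pairwise disjoint open neighbourhoods of these cells, permuted by $\G$. Let $U_i$ be their union. The $n$ open sets $\G\backslash(\wM\times U_i)$ cover $Y$. Since $E'$ is simply connected we have $\pi_1(Y)=\G$, and the fundamental group of each component of these sets maps into the stabilizer of a cell. Hence the cover is amenable.

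\smallskip
(3)$\Rightarrow$(4). Frigerio proved that, if a space $Y$ has an amenable open cover of multiplicity at most $n$, then $H_n(Y)$ maps to zero in the $\ell^1$-homology of $Y$~\cite{Fri22}. The conclusion follows by naturality.

\smallskip
(4)$\Rightarrow$(1). This holds for every closed manifold~\cite{Loh08}.
\end{proof}

\section{Manifolds with a hierarchy}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M=X_0,\dots,X_m$ be a hierarchy, and put $M_i=D(X_i)$. By Lemma~\ref{doubles}(2), the manifold $M_{i+1}$ is obtained by cutting $M_i$ along an essential hypersurface and doubling. Since $\|M\|=0$, the Cutting Theorem gives
$$\|M_m\|=0\ ,\qquad b_k^{(2)}(M)\leq2^{-m}\,b_k^{(2)}(M_m)\ .$$
Every component of $M_m$ is a reflection manifold, so $b_k^{(2)}(M_m)=0$ by Theorem~\ref{converse}. Hence the $L^2$-Betti numbers of $M$ vanish, and so does their alternating sum $\chi(M)$.
\end{proof}

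\section{Non-positive curvature}

\begin{proof}[Proof of Theorem~\ref{ricci}]
Suppose that $\|M\|=0$. By the proof of Theorem~\ref{converse}, we have $[M]_\calV=0$ for a countable $\G$-set $\calV$ with virtually abelian stabilizers. Let $E_s\subseteq E=E\calV$ be the union of the cells with non-trivial stabilizer. The action is free outside $E_s$, so $H_n^\G(E,E_s)=H_n(\G\backslash E,\G\backslash E_s)$. It follows that the projection
$$\G\backslash(\wM\times E_s)\to M$$
is surjective on $H_n$.

For a non-trivial virtually abelian subgroup $A<\G$, let $P(A)\subseteq\wM$ be the union of the minimal sets of the abelian subgroups of finite index in $A$. By the Flat Torus Theorem~\cite[Chapter II.7]{BH99}, this is a directed union of non-empty convex sets, so it is contractible. Moreover, $P(A')\subseteq P(A)$ if $A<A'$. By induction on cells we construct an equivariant map $\wM\times E_s\to\wM$ which sends $\wM\times\sigma$ into $P(\G_\sigma)$ for every cell $\sigma$. Since $\wM$ is contractible, this map is equivariantly homotopic to the projection. So it must be surjective.

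Each $P(A)$ is contained in the parallel set of an axis of an element of $A$. This parallel set is closed, and splits isometrically as a product with $\R$. Hence the Ricci tensor is degenerate at all its interior points. By Baire's Theorem, countably many such sets cannot cover the non-empty open set where the Ricci curvature is negative definite. This is a contradiction.
\end{proof}

Our arguments use real coefficients, and they only provide an amenable cover of a space dominating $M$. We leave the following problem open.

\begin{quest}
Does every $n$-dimensional reflection manifold with zero simplicial volume itself admit an amenable open cover of multiplicity at most $n$?
\end{quest}

\begin{thebibliography}{BBF+14}

\bibitem[Ago]{Ago} I.~Agol, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, arXiv:math/9906182.

\bibitem[AST07]{AST07} I.~Agol, P.~A. Storm, and W.~P. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. \textbf{20} (2007), 1053--1077.

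\bibitem[BBF+14]{BBF14} M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini, and M.~B. Pozzetti, \emph{Isometric embeddings in bounded cohomology}, J. Topol. Anal. \textbf{6} (2014), 1--25.

\bibitem[BFR]{BFR} M.~Bucher, S.~Francaviglia, and G.~Rago, \emph{Angle cocycles, Euler characteristic, and simplicial volume of smooth manifolds}, arXiv:2610.32342.

\bibitem[BH99]{BH99} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Dav83]{Dav83} M.~W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. \textbf{117} (1983), 293--324.

\bibitem[Dav08]{Dav08} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DE14]{DE14} M.~W. Davis and A.~L. Edmonds, \emph{Euler characteristics of generalized Haken manifolds}, Algebr. Geom. Topol. \textbf{14} (2014), 3701--3716.

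\bibitem[FM23]{FM23} R.~Frigerio and M.~Moraschini, \emph{Gromov's theory of multicomplexes with applications to bounded cohomology and simplicial volume}, Mem. Amer. Math. Soc. \textbf{283} (2023).

\bibitem[FR11]{FR11} B.~Foozwell and H.~Rubinstein, \emph{Introduction to the theory of Haken $n$-manifolds}, Topology and geometry in dimension three, Contemp. Math., vol. 560, 2011, pp.~71--84.

\bibitem[Frd15]{Frd15} J.~Friedman, \emph{Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture}, Mem. Amer. Math. Soc. \textbf{233} (2015).

\bibitem[Fri17]{Fri17} R.~Frigerio, \emph{Bounded cohomology of discrete groups}, Mathematical Surveys and Monographs, vol. 227, American Mathematical Society, 2017.

\bibitem[Fri22]{Fri22} R.~Frigerio, \emph{Amenable covers and $\ell^1$-invisibility}, J. Topol. Anal. \textbf{14} (2022), 421--437.

\bibitem[Gro82]{Gro82} M.~Gromov, \emph{Volume and bounded cohomology}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{56} (1982), 5--99.

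\bibitem[Gro93]{Gro93} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser., vol. 182, Cambridge University Press, 1993.

\bibitem[Kue11]{Kue11} T.~Kuessner, \emph{Generalizations of Agol's inequality and nonexistence of tight laminations}, Pacific J. Math. \textbf{251} (2011), 109--172.

\bibitem[KW]{KW} I.~Kim and X.~Wan, \emph{Positivity of simplicial volume for closed nonpositively curved four-manifolds with nonzero Euler characteristic}, preprint, 2025.

\bibitem[LMR22]{LMR22} C.~L\"oh, M.~Moraschini, and G.~Raptis, \emph{On the simplicial volume and the Euler characteristic of (aspherical) manifolds}, Res. Math. Sci. \textbf{9} (2022).

\bibitem[L\"oh08]{Loh08} C.~L\"oh, \emph{Isomorphisms in $\ell^1$-homology}, M\"unster J. Math. \textbf{1} (2008), 237--266.

\bibitem[LS20]{LS20} C.~L\"oh and R.~Sauer, \emph{Bounded cohomology of amenable covers via classifying spaces}, Enseign. Math. \textbf{66} (2020), 151--172.

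\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[LW]{LW} X.~Lai and X.~Wan, \emph{Positivity of simplicial volume and uniqueness for the twelve-vertex flag three-spheres}, arXiv:2610.34743.

\bibitem[Mes90]{Mes90} G.~Mess, \emph{Examples of Poincar\'e duality groups}, Proc. Amer. Math. Soc. \textbf{110} (1990), 1145--1146.

\bibitem[Mil]{Mil} F.~Milizia, \emph{Simplicial maps between spheres and Davis' manifolds with positive simplicial volume}, arXiv:2409.08336.

\bibitem[OS16]{OS16} B.~Okun and K.~Schreve, \emph{The $L^2$-(co)homology of groups with hierarchies}, Algebr. Geom. Topol. \textbf{16} (2016), 2549--2569.

\bibitem[Sau09]{Sau09} R.~Sauer, \emph{Amenable covers, volume and $L^2$-Betti numbers of aspherical manifolds}, J. Reine Angew. Math. \textbf{636} (2009), 47--92.

\end{thebibliography}
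\end{document}
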